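# Regularity and stability of epitaxially strained films in three and higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an ε-regularity theorem, in every dimension, for the variational model of a linearly elastic film on a mismatched substrate. Outside a closed set of measure zero, a minimizing film has a $C^{1,\alpha}$ profile, has no cracks, and meets the substrate at zero angle. Such results were known only in the plane. As applications, we prove Bonacini's conjecture that strictly stable three-dimensional films are $L^\infty$-local minimizers, and we show that the flat film is the unique global minimizer below a positive critical thickness.

## 1. Introduction

### 1.1 Previous results

A strained film occupies the region $\{0<y<h(x)\}$. Its energy is the elastic energy of a displacement $u$ plus the surface energy of the graph of $h$. Minimizing sequences may develop vertical walls and vertical cracks.

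In the plane the theory is well developed. Existence is due to Bonnetier and Chambolle [BC]. Regularity and the zero contact angle are due to Fonseca, Fusco, Leoni and Morini [FFLM]; see also [DF, DP]. Fusco and Morini [FM] proved that strictly stable critical points are $L^\infty$-local minimizers and that thin flat films are global minimizers. This regularity theory rests on an interior ball condition, which is special to the plane.

In dimension three and higher, existence was proved by Chambolle and Solci [CS] for energies controlling the full gradient, and by Crismale and Friedrich [CF] for linear elasticity. To my knowledge, no smoothness of the free surface of these minimizers was known. Bonacini [B] proved that strictly stable three-dimensional films are minimal among nearby profiles whose displacements obey a fixed Lipschitz bound. He conjectured that the bound is unnecessary, and identified the missing regularity theory as the obstacle [B, Remark 6.7]. Scaling laws and a small-volume wetting effect were obtained for related models in [GZ, BGZ].

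For the related Griffith fracture problem in higher dimensions, one knows density estimates [CCI], uniform rectifiability [L], and ε-regularity under a separation hypothesis [LL]. Those arguments modify a minimizer inside a ball, which in general violates the graph constraint.

### 1.2 Setting

Let $N=n+1\ge2$ and write $z=(x,y)\in\mathbb R^n\times\mathbb R$. The base $\omega$ is the unit torus $\mathbb T^n$ or a bounded Lipschitz domain. The data are as follows.

- $W(\xi)=\frac12\mathbb C\xi:\xi$ is positive definite on symmetric matrices.
- $\psi$ is positively 1-homogeneous, and positive and $C^3$ away from $0$. Its Hessian at each unit vector $\nu$ is positive definite on $\nu^\perp$. We set $f(p)=\psi(-p,1)$ and $H_\psi h=-\operatorname{div}\nabla f(\nabla h)$.
- The substrate displacement $u_0=u_0(x)$ is smooth, with $\|\nabla u_0\|_{C^1}<\infty$.

For $h\in BV(\omega)$, $h\geq0$, let $\Omega_h=\{y<h(x)\}\subset\omega\times\mathbb R$. Let $\Omega_h^1$ be its set of density points and $\partial^*\Omega_h$ its essential boundary. A *configuration* is a triple $\mathbf c=(h,K,u)$ of finite energy with the following properties.

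- The crack $K\subset\Omega_h^1$ is $\mathcal H^n$-measurable and rectifiable.
- The *defect set* $Z=K\cup((\omega\times\mathbb R)\setminus\Omega^1_h)$ lies in $\{y\ge0\}$ and satisfies $Z+te_N\subset Z$ for all $t>0$.
- $u\in GSBD^2_{\rm loc}(\omega\times\mathbb R)$ (see [DM]), $u=u_0$ for $y<0$, $u=0$ outside $\Omega_h$, and $\mathcal H^n(J_u\setminus Z)=0$.

On the torus, $\nabla u_0$, $h$, $K$ and $(u-u_0)1_{\Omega_h}$ are periodic. Uniqueness statements are understood up to null sets. The energy is
$$G(\mathbf c)=\int_{\{y>0\}}W(e(u))\,dz+f(Dh)(\omega)+\kappa(\omega).$$
Here $e(u)$ is the symmetric gradient and, for $A\subset\omega$,
$$f(Dh)(A)=\int_{\partial^*\Omega_h\cap(A\times\mathbb R)}\psi(\nu)\,d\mathcal H^n,\qquad \kappa(A)=\int_{K\cap(A\times\mathbb R)}(\psi(\nu)+\psi(-\nu))\,d\mathcal H^n .$$

For Lipschitz $h$ and $K=\emptyset$ this is the linearly elastic functional of [B]. For $\psi=|\cdot|$ the crack term is $2\mathcal H^n(K)$, and rectifiability need not be assumed. The minimizers of [CF] then minimize $G$ (Remark 3). For Lipschitz $g\geq 0$ we write $\mathbf c_g=(g,\emptyset,u_g)$, where $u_g$ is the unique minimizer of the elastic energy.

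Fix obstacles $0\le h_-<h_+$ of class $C^2$ with bounded derivatives; we allow $h_+\equiv\infty$. A configuration is *admissible* if $h_-\le h\le h_+$ and $Z\subset\{y\ge h_-(x)\}$. An admissible $\mathbf c$ is a *$(\Lambda,\vartheta)$-minimizer*, where $\Lambda>0$ and $\vartheta\ge0$, if
$$G(\mathbf c)\le G(\mathbf c')+\Lambda\|h-h'\|_{L^1}+\vartheta\qquad\text{for all admissible }\mathbf c'.$$
When $\vartheta=0$ we call it a *$\Lambda$-minimizer*. Volume-constrained minimizers, as in Lemma 1 below, are $\Lambda$-minimizers.

### 1.3 New results

**Theorem A (regularity).** *Let $\mathbf c=(h,K,u)$ be a $\Lambda$-minimizer, in any dimension. Let $R$ be the set of $x\in\omega$ for which there is $p\in\mathbb R^n$ with*
$$(|Dh-p|+\kappa)(D_r(x))=o(r^n)\quad\text{as }r\to0,$$
*where $D_r(x)\subset\mathbb R^n$ is the disc of radius $r$ about $x$. Then:*

1. *$R$ is open, $|\omega\setminus R|=0$, and $\mathcal H^n(K\cap(R\times\mathbb R))=0$.*
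2. *$h\in W^{2,q}_{\rm loc}(R)$ for all $q<\infty$, so $h\in C^{1,\alpha}_{\rm loc}(R)$ for all $\alpha<1$. Moreover $u$ is Lipschitz on $\Omega_h\cap(D\times\mathbb R)$ for every disc $D\Subset R$.*
3. *The contact angle is zero: $\nabla h=0$ on $R\cap\{h=0\}$.*
4. *If $\mathbf c$ is a volume-constrained minimizer, then $W(e(u))(x,h(x))+H_\psi h(x)$ is constant on $R\cap\{0<h<h_+\}$. If $\psi$ is smooth, $h$ is smooth there.*

Membership in $R$ involves no smallness condition on the strain. The quantitative version is Theorem 8. We do not estimate the Hausdorff dimension of $\omega\setminus R$.

A *critical pair* on $\mathbb T^n$ is a configuration $\mathbf c_h$ such that $h>0$, $h$ and $u_h$ are $C^2$ up to the boundary of the film, and $W(e(u_h))+H_\psi h$ is constant on the graph. It is *strictly stable* if its second variation is positive on all nonzero volume-preserving $H^1$ perturbations [B, Section 4].

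**Theorem B (Bonacini's conjecture).** *Let $N\in\{2,3\}$, let $u_0$ be as in [B], and let $\mathbf c_h$ be a strictly stable critical pair. There is $\delta>0$ such that $G(\mathbf c)>G(\mathbf c_h)$ for every configuration $\mathbf c=(g,K,v)\neq\mathbf c_h$ with*
$$\int g=\int h,\qquad \|g-h\|_\infty\le\delta,\qquad K\subset\{y\ge h-\delta\}.$$
*In particular, this holds for Lipschitz $g$ and arbitrary $H^1$ displacements $v$.*

The proof shows, in every dimension, that isolated $W^{2,q}$-local minimality of a critical pair implies this conclusion.

Now let $\omega=\mathbb T^n$ and $u_0=e_0A_0x$, with a fixed matrix $A_0$ and mismatch $e_0>0$. Let $u^\flat=u_0+y\mathbf b$, where $\mathbf b\in\mathbb R^N$ minimizes $W^\flat:=W(e(u^\flat))$. The *flat film* of thickness $d$ has $h\equiv d$, no crack, and displacement $u^\flat$ in the film.

**Theorem C (critical thickness).** *In every dimension there is $d_*\in(0,\infty]$ such that the flat film minimizes $G$ among all configurations of volume $d$ if and only if $d\le d_*$. For $d<d_*$ it is the only minimizer. Moreover*
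$$d_*\ge c/(e_0^2+e_0^{2N}).$$
*If $W^\flat>0$, then $d_*\le Ce_0^{-2N}$ for large $e_0$. The constants $c,C>0$ do not depend on $e_0$.*

### 1.4 Method

A crack can be filled only together with everything below it, and a new cut must be continued up to the free surface. We therefore work in whole vertical columns, whose height can be arbitrarily large compared with their width. There are two main new ingredients.

- Lemma 4 removes all cracks from a column, at a lateral cost that is superlinear in the surface excess.
- We measure the strain by the largest energy carried by a subset of the column with the volume of a cube. Unlike the normalized energy of the whole column, this quantity decays.

We also use several known ideas: gluing rigid motions on a Whitney covering [CCI], Lipschitz truncation [AF], De Giorgi's excess decay in the form of [AG], the coupling of bulk and surface decay as in [AFP], and the penalization scheme of [FM, B].

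## 2. Preliminaries

Balls in $\mathbb R^N$ are written $B_r(z)$, and $\Pi_r(x)=D_r(x)\times(0,\infty)$. The centre $0$ is omitted. On the torus, discs have radius at most $1/4$ before rescaling. Unless stated otherwise, constants depend only on $N,\mathbb C,\psi$ and a number $L\geq1$ that bounds $|\nabla h_\pm|$ and the slopes $p$ under consideration.

We use standard facts on $BV$ functions [AFP], linear Schauder and $L^q$ estimates, and the following two inequalities, in which $1<q<\infty$. A *rigid motion* is an affine map $a$ with $e(a)=0$.

**Korn's inequality.** On a bounded Lipschitz domain, $\|\zeta-a\|_{W^{1,q}}\le C\|e(\zeta)\|_{L^q}$, where $a$ is the projection of $\zeta$ on rigid motions. One can take $a=0$ if $\zeta$ vanishes on a fixed fraction of the domain. By scaling, $\|\nabla\zeta\|_2\le C\|e(\zeta)\|_2$ on the subgraph of an $L$-Lipschitz function on $\mathbb R^n$, when $\zeta$ has bounded support. Cutting off over many periods gives the same for periodic $\zeta$ vanishing for $y<0$.

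**Theorem of Cagnetti, Chambolle and Scardia [CCS].** Let $U$ be a bounded Lipschitz domain and $u\in GSBD^q(U)$. There is $v\in W^{1,q}(U)$ with
$$|\{u\ne v\}|\le C\,\mathcal H^n(J_u)^{N/n},\qquad \|e(v)\|_q\le C\|e(u)\|_q.$$
The constant $C=C(U,q)$ is invariant under dilations.

If $a\in C^2$, $g\in BV$, and $\hat g$ is $\max(g,a)$ or $\min(g,a)$, then as measures
$$f(D\hat g)\le f(Dg)-\nabla f(\nabla a)\cdot D(g-\hat g).\tag{1}$$
For smooth $g$ this is convexity. The general case follows by mollification and lower semicontinuity.

**Lemma 1.** *Let $h_-=0$, let $h_+\in(d,\infty]$ be constant, and assume $\omega=\mathbb T^n$ or $\nabla f(0)=0$. Suppose $\mathbf c$ minimizes $G$, up to an error $\vartheta$, among admissible configurations with $\int h=d|\omega|$. Then $\mathbf c$ is a $(\Lambda,\vartheta)$-minimizer for every $\Lambda>\sup W(e(u_0))/(1-d/h_+)$.*

*Proof.* We correct the volume of an admissible $\mathbf c'$. If the volume is too large, remove the material above a suitable height. By (1), this does not increase the energy.

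If the volume is too small, translate $\mathbf c'$ upwards by $t\le h_+$ and remove the material above $h_+$. This costs at most $t|\omega|\sup W(e(u_0))$. It adds the volume $\int\min(t,h_+-h')\ge t|\omega|(1-d/h_+)$. Choose $t$ so that the volume is right. ∎

### The two excesses

Put $f_p(q)=f(p+q)-f(p)-\nabla f(p)\cdot q$. For $|p|\le L$, this function is comparable to $V(q)=\sqrt{1+|q|^2}-1$. Define the nonnegative measure $\xi_p=f_p(Dh-p)+\kappa$, and set
$$X(x,r,p)=\frac{\xi_p(D_r(x))}{r^n},\qquad E(x,r)=\frac1{r^{n}}\sup\Big\{\int_A|e(u)|^2:\ A\subset\Pi_r(x),\ |A|\le r^N\Big\}.$$
For Borel sets $A\subset\omega$ and $U\subset A\times\mathbb R$ we have
$$|Dh-p|(A)\le C\big(\xi_p(A)+|A|^{1/2}\xi_p(A)^{1/2}\big),\tag{2}$$
$$\mathcal H^n((\partial^*\Omega_h\cup K)\cap U)\le C\big(\xi_p(A)+|\{x\in A:(x,h(x))\in U\}|\big).\tag{3}$$
The first is Cauchy–Schwarz. For the second, remove from $A$ the Lebesgue points $x$ of $h$ with $(x,h(x))\notin U$. No point of $\partial^*\Omega_h\cap U$ lies over them. The area over the remaining set $A'$ is at most $C(|A'|+\xi_p(A'))$.

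### Sparse balls

Call a ball $B$ of radius $s$ *sparse* if $\mathcal H^n_\infty(Z\cap B)\le\varepsilon_1s^n$. Here $\mathcal H^n_\infty$ is Hausdorff content and $\varepsilon_1=\varepsilon_1(N)$ is small. Write
$$[u]_B=\Big(\frac1{|B|}\int_B|e(u)|^{3/2}\Big)^{2/3}.$$

**Lemma 2.**

(a) *A downward translate of a sparse ball is sparse.*

(b) *Let $\beta$ be a ball of radius $s$ contained in a sparse ball of radius at most $2s$. There is a rigid motion $a$ with $|u-a|\le Cs[u]_\beta$ on nine tenths of $\beta$.*

(c) *If $B_s(z)$ is not sparse and $|B_{2s}(z)\setminus\Omega_h|<\frac12|B_s|$, then $\mathcal H^n((\partial^*\Omega_h\cup K)\cap B_{2s}(z))\ge cs^n$.*

*Proof.* (a) This follows from $Z+te_N\subset Z$.

(b) Cover $Z\cap\beta$ by open balls with $\sum r_i^n\le C\varepsilon_1s^n$, and set $u$ to zero on their union. This changes $u$ on a small fraction of $\beta$. The new jump set has measure at most $C\varepsilon_1s^n$. Apply [CCS] with $q=3/2$, then the Korn and Chebyshev inequalities.

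(c) This is the boxing argument. Each point of $B_s(z)$ where $\Omega_h$ has density $0$ is the centre of a ball of radius $t<s$ that is exactly half filled by $\Omega_h$. That ball contains perimeter at least $ct^n$. Vitali's covering lemma therefore bounds the content of these points by $C\mathcal H^n(\partial^*\Omega_h\cap B_{2s}(z))$. The rest of $Z$ lies in $\partial^*\Omega_h\cup K$. ∎

**Remark 3.** The relaxed energy of [CF] is $G$ with $\psi=|\cdot|$ and the particular crack $K_u=\Omega_h^1\cap\bigcup_{t\ge0}(J_u+te_N)$. Every configuration satisfies $\mathcal H^n(K_u\setminus K)=0$, so the minimizers of [CF] also minimize $G$.

Indeed, by Lemma 2(c), all small balls centred at $\mathcal H^n$-almost any $z'\in K_u\setminus K$ are sparse. By (a), the same holds at a jump point $z$ at or below $z'$. By (b), a jump at $z$ forces $\limsup_{s\to0}s^{2-N}\int_{B_s(z)}|e(u)|^2>0$. Such points $z$ form an $\mathcal H^{N-2}$-null set, and the vertical lines through them form an $\mathcal H^n$-null set.

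## 3. Removing the cracks from a column

Let $\mathbf c$ be a $(\Lambda,\vartheta)$-minimizer, and put
$$\Lambda_0=\Lambda+\|\nabla u_0\|_{C^1}^2+\|\nabla^2h_-\|_\infty+\|\nabla^2h_+\|_\infty,$$
omitting the last term if $h_+\equiv\infty$. Given $D_r(x_0)\Subset\omega$, we rescale to $h(x_0+rx)/r$ and $r^{-1/2}u(x_0+rx,ry)$. This preserves $X$ and $E$. After rescaling, each of $\Lambda$, $\vartheta$, $\|\nabla u_0\|^2_{C^1}$ and $\|\nabla^2h_\pm\|_\infty$ is at most
$$\lambda=\Lambda_0r+\vartheta r^{-n}.$$

In Sections 3 and 5 we work in this normalization. We write
$$X=X(0,1,p)\le1,\qquad E=E(0,1),\qquad \bar E=E+\lambda .$$
Let $\ell$ be the affine function with gradient $p$ and the same mean as $h$ on $D_1$. By (2), $\|h-\ell\|_{L^1(D_1)}\le CX^{1/2}$.

**Lemma 4.** *If $X$ is small, there are a constant $t_0\ge1$, a Borel function $b\ge h_-$ on $D_{1/2}$, a decreasing family of sets $O_t\subset\{y>0\}$ with $O_\infty=\emptyset$, and fields $v_t$ for $t\in[t_0,\infty]$, of class $H^1$ on bounded parts of $D_{1/2}\times\mathbb R$, such that:*

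(a) *$b\le h$ a.e., and $\int_{D_{1/2}}(h-b)\le CX^{1+1/n}$;*

(b) *$\int_0^\infty t|O_t|\,dt\le C$, and hence $|O_t|\le Ct^{-2}$;*

(c) *$v_t=u$ a.e. on $\{y<b\}\setminus O_t$, and $e(v_t)=0$ for $y>\ell+1$;*

(d) *$|e(v_t)|^2\le Ct^2\bar E$, and $\int_A|e(v_t)|^2\le C(1+|A|)\bar E$ for every measurable $A$.*

*Proof.* **Step 1: a deep defect has a large excess.** Fix a Lebesgue point $x\in D_{3/4}$ of $h$. For $s\le 1/16$, let $h_s$ be the mean of $h$ on $D_{2s}(x)$. Put
$$\ell_s(x')=h_s+p\cdot(x'-x),\qquad \theta(s)=s^{-n}\xi_p(D_{2s}(x)).$$
By (2) and Poincaré's inequality,
$$\int_{D_{2s}(x)}|h-\ell_s|\le Cs^N(\theta(s)+\theta(s)^{1/2}).\tag{4}$$
Let $k_0=8(L+1)$. We claim that there is $\gamma\in(0,1)$ such that
$$T\ge k_0s\ \text{ and }\ B_s(x,h_s-T)\text{ is not sparse}\quad\Longrightarrow\quad s\theta(s)\ge\gamma T.\tag{5}$$

Suppose that $s\theta(s)<\gamma T$. Consider the balls $B_{2s}(x,h_s-T+4js)$ for integers $0\le j\le T/(8s)$. They are disjoint and lie below the graph of $\ell_s-T/4$. By (4),
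$$|\{x'\in D_{2s}(x):h<\ell_s-T/4\}|\le C\gamma^{1/2}s^n.$$
So each ball meets the complement of $\Omega_h$ in measure at most $C\gamma^{1/2}s^N$. For small $\gamma$, Lemma 2(a) and (c) show that each ball contains area at least $cs^n$ of $\partial^*\Omega_h\cup K$. Summing and using (3),
$$cs^{n-1}T\le C(\theta(s)+\gamma^{1/2})s^n\le C\gamma^{1/2}s^{n-1}T.$$
This is false for small $\gamma$, which proves (5).

**Step 2: the function $b$.** Let $s_1=(X/\gamma)^{1/n}$, so that $\theta(s)\ge\gamma$ implies $s\le s_1$. Define $I(x)=\int_0^{2s_1}\theta(s)\,ds$. By Fubini's theorem,
$$\int_{D_{3/4}}I\le Cs_1X= CX^{1+1/n}.$$
Since $\theta(s')\ge2^{-n}\theta(s)$ for $s\le s'\le2s$, we have $\sum_{j\ge0}2^{-j}s\,\theta(2^{-j}s)\le CI(x)$ whenever $s\le s_1$. Now sum (4) over dyadic scales, using $\theta^{1/2}\le1+\theta$, and $\theta\le1$ at scales above $s_1$. This gives
$$|h(x)-h_s|\le C_1(s+I(x))\qquad(s\le1/16).\tag{6}$$

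Set $k=k_0+C_1$ and $B(z,s)=B_s(z-kse_N)$. Suppose $z=(x,y)$ and $B(z,s)$ is not sparse. With $T=h_s-y+ks$, estimate (6) gives
$$h(x)-y\le C_1I(x)+T-k_0s.$$
If $T\ge k_0s$, then (5) gives $s\le s_1$ and $T\le CI(x)$. So in all cases $h(x)-y\le C_2I(x)$, for a constant $C_2\ge C_1$.

Define $b=\max(h_-,h-C_2I)$ at Lebesgue points, and $b=h_-$ elsewhere. Then (a) holds. If $y<h_-(x)$, the ball $B(z,s)$ misses $Z$, because $k\ge L+1$. Therefore
$$B(z,s)\text{ is sparse whenever }x\in D_{3/4},\ y<b(x),\ s\le1/16.\tag{7}$$

Put $\sigma=1/100$. By (6) and $h_-(x)\le h_s+2Ls$, for a.e. $x$ we have
$$b(x)\le h_s+Cs\le\ell(x)+Cs+Cs^{-n}X^{1/2}.$$
Fixing $s$ small and then taking $X$ small, we obtain $b\le\ell+\sigma/2$.

**Step 3: the sets $O_t$.** By the definition of $E$, the set $\Pi_1\cap\{|e(u)|^2>\bar E\}$ has measure at most $1$. Let $\phi$ equal $|e(u)|$ on this set and $0$ elsewhere. Then $\|\phi\|_2^2\le E$, and $|e(u)|\le\phi+\bar E^{1/2}$ on $D_1\times\mathbb R$.

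Let $M=(\mathcal M\phi^{3/2})^{2/3}$, where $\mathcal M$ is the Hardy–Littlewood maximal operator. Then $\|M\|_2^2\le C\bar E$, so the sets $O_t=\{y>0,\ M>t\bar E^{1/2}\}$ satisfy (b). Put
$$F_t=\{x\in D_{3/4},\ y<b(x)\}\setminus O_t.$$
For $z\in F_t$, $t\ge1$ and $s\le1/16$ we have $[u]_{B(z,s)}\le Ct\bar E^{1/2}$. When $y\le0$, this holds because the ball lies in the substrate.

**Step 4: Whitney extension.** Let $U=\{x\in D_{1/2},\ y<\ell(x)+\sigma\}$, a convex set. The set $\{x\in D_{3/4},\,y<\ell\}\setminus F_t$ has measure at most $CX^{1/2}+Ct^{-2}$. So for small $X$ and $t\ge t_0$ we have $\operatorname{dist}(\cdot,F_t)\le2\sigma$ on $U$.

For $0<\epsilon<\sigma$ and $z\in U$, set
$$\rho(z)=\epsilon+\operatorname{dist}(z,F_t),\qquad\beta(z)=B_{\rho(z)}(z-2k\rho(z)e_N).$$
Then $\beta(z)\subset B(z^*,2\rho(z))$ for some $z^*\in F_t$. By (7), Lemma 2(b) gives a rigid motion $a_z$ associated with $\beta(z)$. If $z'\in U$ and $|z'-z|\le\rho(z)/2$, then
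$$[u]_{\beta(z')}\le Cm(z),\qquad m:=\min\{t\bar E^{1/2},\ M+\bar E^{1/2}\}.$$

Subdivide the segment $[z,z']$ into a bounded number of steps, so that consecutive balls $\beta(\cdot)$ overlap in at least half of each. Consecutive rigid motions then differ by at most $C\rho(z)m(z)$ on a fixed fraction of a ball. Since they are affine, such a bound holds on any fixed dilate of that ball. Hence
$$|a_{z'}(z)-a_z(z)|\le C\rho(z)m(z).\tag{8}$$

Take a partition of unity $\{\varphi_i\}$ on $U$ subordinate to balls $B_{\rho(z_i)/4}(z_i)$, $z_i\in U$, with bounded overlap and $|\nabla\varphi_i|\le C/\rho(z_i)$. Let $v^\epsilon=\sum\varphi_ia_{z_i}$. Writing $\odot$ for the symmetrized tensor product,
$$e(v^\epsilon)(z)=\sum_i\nabla\varphi_i(z)\odot(a_{z_i}-a_z)(z).$$
So (8) gives $|e(v^\epsilon)|\le Cm$.

Let $z\in F_t\cap U$ be a point of approximate continuity of $u$ with $M(z)<\infty$. Then $\rho(z)=\epsilon$. As $\epsilon\to0$, the affine map $a_z$ is within $o(1)$ of $u(z)$ on half of $\beta(z)$, and hence at $z$. By (8), $v^\epsilon(z)\to u(z)$.

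By Korn's inequality, a subsequence of $v^\epsilon$ converges weakly in $H^1$ on bounded parts of $U$. The limit $v$ satisfies $v=u$ a.e. on $F_t\cap U$, and $|e(v)|\le Cm$.

Finally, let $\Sigma=U\cap\{y>\ell+\sigma/2\}$, and let $a$ be the projection of $v|_\Sigma$ on rigid motions. Korn's inequality in $L^2$ and in $L^{2N}$ gives
$$\|v-a\|_{L^2(\Sigma)}^2\le C\bar E,\qquad \|v-a\|^2_{L^\infty(\Sigma)}\le Ct^2\bar E.$$
Define $v_t$ to be $v$ below $\Sigma$ and $a$ above $\Sigma$, interpolating with a cutoff in $y-\ell(x)$. Since $b\le\ell+\sigma/2$, both (c) and (d) hold. ∎

From now on $v=v_\infty$.

**Lemma 5 (comparison).** *The following holds for a.e. $\rho\in(1/4,1/2)$. Let $g\in BV$ satisfy $h_-\le g\le h_+$, with $g=h$ outside $D_{1/4}$. Let $\tilde v\in H^1_{\rm loc}(D_{1/2}\times\mathbb R)$ equal $u_0$ for $y<0$ and equal $v$ near $\partial D_\rho\times\mathbb R$. Then*
$$\int_{\Pi_\rho}W(e(u))+(f(Dh)+\kappa)(D_\rho)\le\int_{\Pi_\rho\cap\Omega_g}W(e(\tilde v))+f(Dg)(D_\rho)+C\int_{\partial D_\rho}(h-b)+\lambda(1+\|g-h\|_1).\tag{9}$$

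*Proof.* Use the profile $g$. Use the displacement $\tilde v1_{\Omega_g}$ over $D_\rho$ and $u$ elsewhere. Take as crack
$$K'=\big(K\setminus(D_\rho\times\mathbb R)\big)\cup\big(\{x\in\partial D_\rho,\ y\ge b(x)\}\cap\Omega_g^1\big).$$
The new defect set is closed under upward translation and lies in $\{y\ge h_-\}$.

For a.e. $\rho$, $\mathcal H^n$-almost every point of $\{x\in\partial D_\rho,\,y<b\}$ is a density point of $\{u=v\}\cap\Omega_h$ and a point of approximate continuity of $u$. No jump is created at such points. So the competitor is admissible, and (9) is the minimality inequality. ∎

## 4. A linear estimate, uniform in the thickness

**Lemma 6.** *Let $g\ge0$ on $D_1$ with $\|\nabla g\|_{C^{0,1/4}}\le L$, and let $P=\Pi_1\cap\{y<g\}$. Suppose $w\in H^1(\{x\in D_1,\,-1<y<g\})$ equals $u_0$ for $y<0$ and satisfies $\int_P\mathbb Ce(w):e(\zeta)=0$ for all $\zeta\in H^1_0(\Pi_1)$. Then $\nabla w$ is bounded on $P\cap\Pi_{1/2}$, and there*
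$$|e(w)|^2\le Cm,\qquad m:=\|\nabla u_0\|^2_{C^1}+\sup_{|A|\le1}\int_{A\cap P}|e(w)|^2 .$$

*Proof.* Let $z=(x_0,y)\in P\cap\Pi_{1/2}$, $g_0=g(x_0)$ and $s=\min(g_0,1)/(10(L+1))$. The ball $B_s(z)$ meets at most one of the top and the bottom of $P$. Korn's inequality and the Schauder estimates (interior, Dirichlet or traction) give
$$|e(w)(z)|^2\le Cs^{-N}\int_{P\cap B_s(z)}|e(w)|^2+Cm,$$
and the same estimate with $\nabla w$ in place of $e(w)$. This suffices when $g_0$ is bounded below. For small $g_0$ it remains to prove
$$\int_{P\cap\Pi_{g_0}(x_0)}|\nabla\bar w|^2\le Cmg_0^N,\qquad\bar w=w-u_0.\tag{10}$$

Translate $x_0$ to $0$. Korn's inequality gives $\int_{P\cap\Pi_{1/2}}|\nabla\bar w|^2\le Cm$. Since $g\ge0$, for $|x|<1/2$ we have
$$g(x)\le g(x)+g(-x)\le2g_0+C|x|^{5/4}.$$
For a small constant $\mu$, define the weight
$$\eta(x)=\big((g_0/\mu+|x|)^{-N}-\mu^{-N}\big)^+.$$
It is supported in $D_\mu$ and satisfies $g|\nabla\eta|\le C\mu^{1/4}(\eta+\mu^{-N})$.

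Test the equation with $\eta^2\bar w$ and apply Korn's inequality to $\eta\bar w$:
$$\int_P|\nabla(\eta\bar w)|^2\le C\int_P|\nabla\eta|^2|\bar w|^2+Cm\int\eta^2g\,dx.$$
Poincaré's inequality on vertical lines gives
$$\int_P|\nabla\eta|^2|\bar w|^2\le\int_Pg^2|\nabla\eta|^2|\partial_y\bar w|^2\le C\mu^{1/2}\int_P|\nabla(\eta\bar w)|^2+C_\mu m.$$
Fix $\mu$ small enough to absorb the first term. Since $\int\eta^2g\,dx\le Cg_0^{-N}$, we get $\int_P\eta^2|\nabla\bar w|^2\le Cmg_0^{-N}$. For small $g_0$ we have $\eta\ge cg_0^{-N}$ on $D_{g_0}$, and (10) follows. ∎

## 5. Decay of the excesses

**Proposition 7.** *There is a constant $C_*$, and for each $\tau\in(0,1/8)$ a constant $C_\tau$, with the following property. For every $\delta>0$ there is $\varepsilon(\tau,\delta)>0$ such that $X\le\varepsilon(\tau,\delta)$ implies*
$$E(0,\tau)\le C_*\tau E+\delta X+C_\tau\lambda,\tag{11}$$
$$X(0,\tau,p')\le C_*\tau^2X+C_\tau(E+\lambda)\quad\text{for some }p'\text{ with }|p'-p|^2\le C_*X.\tag{12}$$

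No smallness of $E$ is assumed.

### Proof of (11)

**Step 1: the strain does not concentrate.** Let $J$ be a large integer. By Lemma 4(b), choose $t_1\ge t_0$, depending only on $J$, such that $|O_{t_1}|\le J^{-3N}$. Then choose $t\in[t_1,e^Jt_1]$ with $t^2|O_t|\le C/J$. Put
$$\mathcal B=\Pi_{1/2}\cap\Omega_h\cap(\{y\ge b\}\cup O_t).$$
If $X$ is small in terms of $J$, then
$$t^2|\mathcal B|+J^2|\mathcal B|^{1/N}\le C/J.\tag{13}$$
On $(\Pi_{1/2}\cap\Omega_h)\setminus\mathcal B$, the fields $u,v,v_t$ agree a.e., and so do their strains.

The strain of $v_t-v$ is supported in a set of bounded measure. Hence $\|e(v_t-v)\|_2^2\le C\bar E$ by Lemma 4(d). Cut $\{x\in D_{1/2},\,y<\ell+2\}$ into congruent slanted cylinders of height $6$. The field $v_t-v$ vanishes on at least half of each. Apply Korn's inequality, the embedding $H^1\subset L^{2N/(N-1)}$ and Hölder's inequality in each cylinder, and sum:
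$$\int_{\mathcal B\cap\{y<\ell+2\}}|v_t-v|^2\le C|\mathcal B|^{1/N}\bar E.\tag{14}$$

Divide $(1/4,1/2)$ into $J$ equal intervals. For one of them, say $(r_1,r_2)$,
$$\int_{\mathcal B\cap(\Pi_{r_2}\setminus\Pi_{r_1})}|e(v)|^2\le C\bar E/J.$$
Let $\bar r=(r_1+r_2)/2$. Choose $\rho\in(\bar r,r_2)$ for which Lemma 5 holds and $\int_{\partial D_\rho}(h-b)\le CJX^{1+1/n}$.

Let $\eta(x)$ be a cutoff equal to $1$ on $D_{r_1}$ and $0$ outside $D_{\bar r}$, with $|\nabla\eta|\le CJ$. Let $\chi$ be a cutoff equal to $1$ for $y\le\ell+1$ and $0$ for $y\ge\ell+2$. The field $\tilde v=v+\eta\chi(v_t-v)$ satisfies
$$e(\tilde v)=(1-\eta)e(v)+\eta e(v_t)+\nabla(\eta\chi)\odot(v_t-v).$$
Use it in (9) with $g=h$. The elastic energies cancel outside $\mathcal B$. By (13) and (14), for small $X$,
$$\int_{\mathcal B\cap\Pi_{1/4}}|e(u)|^2\le C\bar E/J+CJX^{1+1/n}+C\lambda\le C\Theta,\qquad\Theta:=\frac{\bar E+X}J+\lambda .$$

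Set $\tilde\ell=\ell+\sup_{D_{1/4}}\ell^-$ and $P=\Pi_{1/4}\cap\{y<\tilde\ell\}$. Since $h\ge0$ and $\ell^-$ is convex, $\tilde\ell-\ell\le C\int_{D_1}\ell^-\le CX^{1/2}$. Thus $P$ differs from $\Pi_{1/4}\cap\Omega_h$ by a set of measure at most $CX^{1/2}$. Using $|e(v_t)|^2\le Ct^2\bar E$, we conclude for small $X$ that
$$\int_{\Pi_{1/4}}|e(u)-e(v_t)1_P|^2\le C\Theta.\tag{15}$$

**Step 2: comparison with a linear solution.** Let $w$ minimize the elastic energy in $P$, with $w=v_t$ on the bottom and on the lateral boundary. Extend $\zeta=v_t-w$ by zero to the half-space $\{y<\tilde\ell\}$, and then by vertical reflection. This gives $\zeta\in H^1_0(\Pi_{1/4})$, and Korn's inequality gives $\|\nabla\zeta\|_2\le C\|e(\zeta)\|_{L^2(P)}$.

Comparing $u$ with $u+s\zeta1_{\Omega_h}$, $s\in\mathbb R$, yields
$$\Big|\int\mathbb Ce(u):e(\zeta)\Big|\le C\lambda^{1/2}\|\nabla\zeta\|_2.$$
So by (15),
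$$\int_P\mathbb Ce(\zeta):e(\zeta)=\int_P\mathbb Ce(v_t):e(\zeta)\le C\Theta^{1/2}\|e(\zeta)\|_{L^2(P)}.$$
Hence $\int_{\Pi_{1/4}}|e(u)-e(w)1_P|^2\le C\Theta$. Lemma 6, rescaled to $D_{1/4}$, now gives $|e(w)|^2\le C(\bar E+\Theta)$ on $P\cap\Pi_{1/8}$. Therefore
$$E(0,\tau)\le C\tau\bar E+C\tau^{-n}\Theta.$$
Taking $J\ge\max(\tau^{-N},C\tau^{-n}/\delta)$ proves (11). ∎

### Proof of (12)

**Step 1: the profile almost minimizes the surface energy.** Let $g\in BV$, with $g-h$ compactly supported in $D_{1/4}$ and $\|g-h\|_1\le1$. Let $\hat g=\max(h_-,\min(g,h_+))$. By (1) and an integration by parts, replacing $g$ by $\hat g$ increases the surface energy by at most $C\lambda$.

Use $\hat g$ and $\tilde v=v$ in (9), with $\int_{\partial D_\rho}(h-b)\le CX^{1+1/n}$. The elastic energies agree on $\{y<b\}$. The rest of $\Pi_\rho\cap\Omega_{\hat g}$ has bounded measure, so Lemma 4(d) applies to it. Adding an affine function to $f$ does not affect the comparison. We obtain
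$$\xi_p(D_{1/4})\le f_p(Dg-p)(D_{1/4})+\Delta,\qquad\Delta=C(\bar E+X^{1+1/n}).\tag{16}$$

**Claim.** *There is $\varepsilon_\tau>0$ such that, if (16) holds with $X\le\varepsilon_\tau$ and $\Delta\le\varepsilon_\tau X$, then $X(0,\tau,p')\le C_*\tau^2X$ for some $p'$ with $|p'-p|^2\le C_*X$.*

The claim implies (12). Indeed, if $\Delta>\varepsilon_\tau X$ and $X$ is small, then $X\le C\bar E/\varepsilon_\tau$, and we can take $p'=p$.

**Step 2: proof of the claim.** Suppose it fails along a sequence with $X_j=\epsilon_j^2\to0$, $\Delta_j=o(\epsilon_j^2)$ and $p_j\to p$. Let $\xi_j$ be the excess measures. Put
$$\varphi_j=(h_j-\ell_j)/\epsilon_j,\qquad Q(q)=\tfrac12\nabla^2f(p)q\cdot q.$$
Let $Y_j$ equal $\nabla\varphi_j$ where $|\nabla\varphi_j|\le\epsilon_j^{-1/2}$, and $0$ elsewhere. Then $\|Y_j\|_2\le C$ and $|D\varphi_j-Y_j|(D_1)\le C\epsilon_j^{1/2}$. Along a subsequence,
$$\varphi_j\to\varphi\ \text{ in }L^1,\qquad Y_j\rightharpoonup\nabla\varphi\ \text{ in }L^2,\qquad\epsilon_j^{-2}\xi_j\overset{*}{\rightharpoonup}\xi .$$
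Taylor's formula and lower semicontinuity give $\xi\ge Q(\nabla\varphi)\,dx$.

For smooth $\chi$ and Borel $A\subset D_{1/2}$ we have
$$\limsup_j\epsilon_j^{-2}\int_AV(\epsilon_j(\varphi_j-\chi))\le C\int_A|\varphi-\chi|^2.\tag{17}$$
To see this, let $\varphi_j^s$ be the mollification of $\varphi_j$ at scale $s<1/2$. Jensen's inequality and $V(sq)\le sV(q)$ give
$$\int_{D_{1/2}}V(\epsilon_j(\varphi_j-\varphi_j^s))\le sV(\epsilon_jD\varphi_j)(D_1)\le Cs\epsilon_j^2.$$
Also $\varphi_j^s\to\varphi^s$ uniformly, and $V(a+b)\le C(V(a)+|b|^2)$. Letting $j\to\infty$ and then $s\to0$ proves (17).

Take $\rho<\rho'<1/4$ with $\xi(\partial D_\rho)=0$, and put $A=D_{\rho'}\setminus D_\rho$. Let $\eta$ be a cutoff between these two discs. Use
$$g=\ell_j+\epsilon_j(\eta\chi+(1-\eta)\varphi_j)$$
in (16). By (17), in the limit
$$\xi(D_\rho)\le\int_{D_\rho}Q(\nabla\chi)+C\xi(\bar A)+C\int_A\Big(|\nabla\chi|^2+\frac{|\chi-\varphi|^2}{(\rho'-\rho)^2}\Big).$$
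By density this holds for all $\chi\in H^1$. Take $\chi=\varphi$ outside $D_\rho$ and let $\rho'\downarrow\rho$. We get
$$\int_{D_\rho}Q(\nabla\varphi)\le\xi(D_\rho)\le\int_{D_\rho}Q(\nabla\chi)\qquad\text{for all }\chi\in\varphi+H^1_0(D_\rho).$$
Thus on $D_{1/4}$ we have $\xi=Q(\nabla\varphi)\,dx$, and $\varphi$ solves a uniformly elliptic equation with constant coefficients. With $q_0=\nabla\varphi(0)$, interior estimates give
$$|q_0|^2<C_*,\qquad\int_{D_\tau}Q(\nabla\varphi-q_0)<C_*\tau^{n+2},$$
for a constant $C_*$ independent of $\tau$ and of the sequence.

Set $p_j'=p_j+\epsilon_jq_0$. The identity $f_{p+q}(z-q)=f_p(z)-f_p(q)-\nabla f_p(q)\cdot(z-q)$ gives
$$\epsilon_j^{-2}\tau^nX_j(0,\tau,p'_j)\to\int_{D_\tau}Q(\nabla\varphi-q_0).$$
This contradicts the choice of the sequence. ∎

## 6. Regularity

**Theorem 8 (ε-regularity).** *For every $L$ there is $\varepsilon_0>0$ with the following property. Let $\mathbf c$ be a $(\Lambda,\vartheta)$-minimizer, let $D_{2r}(x_0)\Subset\omega$, and let $|p|,|\nabla h_\pm|\le L$. Assume*
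$$\Psi:=X(x_0,2r,p)+E(x_0,2r)+\Lambda_0r\le\varepsilon_0.\tag{18}$$
*Then for $x\in D_r(x_0)$ and $(\vartheta/\Lambda_0)^{1/N}<s\le r$ there is $p_{x,s}$ with*
$$|p_{x,s}-p|^2\le C\Psi,\qquad X(x,s,p_{x,s})+E(x,s)\le C\Psi\,(s/r)^{1/2}.\tag{19}$$
*If $\vartheta=0$, then $\kappa(D_r(x_0))=0$ and $h\in C^{1,1/4}(D_r(x_0))$, with*
$$\|\nabla h-p\|_\infty^2+r^{1/2}[\nabla h]_{1/4}^2\le C\Psi.$$

*Proof.* Use Proposition 7 with $L+1$ in place of $L$. Fix $\tau$ with $C_*\tau\le\tau^{1/2}/4$. Put $a=4C_\tau\tau^{-1/2}$ and $\delta=\tau^{1/2}/(4a)$. At the scales $s$ in question, $\lambda\le2\Lambda_0s$. So, while $X$ is small and $|p|\le L+1$, (11) and (12) give
$$X(x,\tau s,p')+aE(x,\tau s)\le\tfrac12\tau^{1/2}\big(X(x,s,p)+aE(x,s)\big)+C\Lambda_0s.$$
For a large constant $a'$, the quantity $X+aE+a'\Lambda_0s$ therefore decreases by the factor $\tau^{1/2}$ at each step. At $s=r$ it is at most $C\Psi$. The changes of slope sum to at most $C\Psi^{1/2}\le1$. So the iteration continues and gives (19).

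If $\vartheta=0$, then (2) and (19) give
$$(|Dh-p_{x,s}|+\kappa)(D_s(x))\le C\Psi^{1/2}s^n(s/r)^{1/4}$$
for all $x\in D_r(x_0)$ and $s\le r$. Hence $\kappa$ and the singular part of $Dh$ vanish on $D_r(x_0)$. Campanato's criterion gives the rest. ∎

### Proof of Theorem A

At a.e. $x$, the vertical section of $\Omega_h^1$ is $(-\infty,h(x))$. If $K$ meets such a vertical line, it contains a segment of it. Since $|K|=0$, the projection of $K$ is a null set. So $\kappa$ is singular, and differentiation of measures gives $|\omega\setminus R|=0$.

Let $x\in R$, with slope $p$. Then $X(x,r,p)\to0$. Fix $\tau$ with $C_*\tau\le1/2$. By (11),
$$E(x,\tau r)\le\tfrac12E(x,r)+o(1)\qquad\text{as }r\to0.$$
So $E(x,r)\to0$ along a geometric sequence of radii, and Theorem 8 applies at some scale. Near $x$ we thus have $\kappa=0$ and $h\in C^{1,1/4}$. This proves assertion 1. Assertion 3 follows because $h\ge0$.

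Over a small disc $D$ about $x$, the field $u$ has no jump in $\Omega_h$. By [CCS] it is of class $H^1$ there. By minimality it satisfies the equation in Lemma 6. After shrinking $D$, it is therefore Lipschitz.

Extend $u$ above the graph as a Lipschitz field. For $\varphi\in C_c^\infty(D)$, compare $h$ with $h+s\varphi$, truncated at the obstacles. The elastic energy changes by at most $C|s|\|\varphi\|_1$. Using (1) and letting $s\to0^\pm$, we get
$$\Big|\int\nabla f(\nabla h)\cdot\nabla\varphi\Big|\le C\|\varphi\|_1.$$
So $H_\psi h\in L^\infty(D)$. Difference quotients give $h\in W^{2,2}_{\rm loc}$. The $L^q$ theory for equations with continuous coefficients then gives assertion 2.

On $R\cap\{0<h<h_+\}$, Schauder estimates show that $u$ is $C^{1,\alpha}$ up to the graph. Variations of $h$ with zero mean give the equation in assertion 4. Alternating Schauder estimates for $h$ and $u$ gives smoothness. ∎

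The error $\vartheta$ lets us apply Theorem 8 directly to minimizing sequences. This provides the existence result needed for Theorems B and C.

**Corollary 9.** *Let $\omega=\mathbb T^n$. Let $\mathbf c_j$ be $(\Lambda,\vartheta_j)$-minimizers for fixed obstacles, with $\vartheta_j\to0$ and with bounded energies and volumes. Suppose (18) holds for all $j$ and all $x_0$, with fixed $r$ and $L$. Then along a subsequence $h_j\to g$ in $L^1$, where $g\in C^{1,1/4}$ and $G(\mathbf c_g)\le\liminf G(\mathbf c_j)$.*

*Proof.* Compactness in $BV$ gives $g$, and the surface energy is lower semicontinuous. The bounds on $|Dh_j-p_{x,s}|$ given by (19) pass to the limit for every $s\le r$. So $g\in C^{1,1/4}$.

Fix $t\in(0,1/2)$ and let $U=\{-1<y<g-t\}$. Cover $\mathbb T^n$ by discs of radius $s$ with bounded overlap. For large $j$, (3) and (19) give
$$\mathcal H^n(J_{u_j}\cap U)\le C(s/r)^{1/2}+C|\{h_j<g-t\}|.$$
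Since $s$ is arbitrary, the left side tends to $0$.

Apply [CCS] on the part of $U$ over a cube containing several periods. Outside sets of vanishing measure, the $u_j$ agree with $H^1$ fields whose strains are bounded in $L^2$. These fields equal $u_0$ on most of $\{-1<y<-t\}$, so they are bounded in $H^1$. Along a subsequence, $u_j$ therefore converges in measure on $U$ to an $H^1$ field, and the elastic energy on $U$ is lower semicontinuous.

Let $t\to0$ and take a diagonal subsequence. By Korn's inequality, the limit is an $H^1$ competitor for $u_g$. ∎

## 7. Proof of Theorem B

We use the following result of Bonacini: [B, Theorem 5.2], in the linearly elastic form recorded in the proof of [B, Theorem 6.6]. For $N\in\{2,3\}$ and $q>2N$, a strictly stable critical pair satisfies $G(\mathbf c_g)>G(\mathbf c_h)$ whenever $g\ne h$, $\int g=\int h$, and both $\|g-h\|_{W^{2,q}}$ and $\|\nabla u_g-\nabla u_h\|_\infty$ are small. Here $u_h$ is extended above the graph as a $C^1$ field.

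Let $\mu$ be the constant value of $W(e(u_h))+H_\psi h$, and put $\Lambda=|\mu|+1$. Take the obstacles $h_\pm=h\pm\delta$. For admissible $\mathbf c=(g,K,v)$ define
$$G_\Lambda(\mathbf c)=G(\mathbf c)+\Lambda\Big|\int(g-h)\Big|.$$
It suffices to show that $\mathbf c_h$ is the only minimizer of $G_\Lambda$ when $\delta$ is small. Constants in this section may depend on $\mathbf c_h$.

**Step 1: low energy forces small excess.** Let $\delta_j\to0$. Let $\mathbf c_j=(g_j,K_j,v_j)$ be admissible for $\delta_j$, with $G(\mathbf c_j)\le G(\mathbf c_h)+\delta_j$. The field $v_j$ is $H^1$ below the graph of $h-\delta_j$. By Korn's inequality, a subsequence converges weakly in $H^1_{\rm loc}(\Omega_h)$ to a competitor for $u_h$.

By lower semicontinuity, the elastic and surface energies of $\mathbf c_j$ are each asymptotically at least those of $\mathbf c_h$. So each converges to that of $\mathbf c_h$, and the limit field is $u_h$. It follows that
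$$e(v_j)\to e(u_h)1_{\Omega_h}\ \text{ in }L^2(\{y>0\}),\qquad f(Dg_j)+\kappa_j\overset{*}{\rightharpoonup}f(\nabla h)\,dx.$$
Also $Dg_j\overset{*}{\rightharpoonup}\nabla h\,dx$. Hence, for each fixed small $r$,
$$\limsup_j\ \sup_x\big(X_j(x,2r,\nabla h(x))+E_j(x,2r)\big)\le Cr.$$

Fix $r$ small. We conclude that, for small $\delta$, every admissible $\mathbf c$ with $G(\mathbf c)\le G(\mathbf c_h)+\delta$ satisfies (18) at every point. By Corollary 9, $G_\Lambda$ has a minimizer. By Theorems 8 and A, every minimizer has the form $\mathbf c_g$, with $g\in W^{2,q}$ and $\|g\|_{C^{1,1/4}}\le C$ uniformly in $\delta$.

**Step 2: convergence in $W^{2,q}$.** Let $\mathbf c_{g_j}$ be minimizers for $\delta_j\to0$. Then $g_j\to h$ in $C^1$. By Schauder estimates and uniqueness of $u_h$, suitable extensions of $u_{g_j}$ converge to $u_h$ in $C^1$ on the films. So $W_j(x):=W(e(u_{g_j}))(x,g_j(x))$ satisfies
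$$W_j+H_\psi h\to\mu\quad\text{uniformly}.$$

Suppose $\int g_j>\int h$. Vary $g_j$ in the admissible direction $\varphi=h-\delta_j-g_j\le0$, keeping the extended displacement fixed. Convexity gives $\int\varphi H_\psi g_j\le\int\varphi H_\psi h$. So for large $j$ the derivative of $G_\Lambda$ is at most
$$\int(W_j+H_\psi h)\varphi-\Lambda\|\varphi\|_1<0,$$
which contradicts minimality. The case $\int g_j<\int h$ is symmetric. Hence $\int g_j=\int h$.

The open set $A_j=\{|g_j-h|<\delta_j\}$ is therefore nonempty. On it, $W_j+H_\psi g_j$ equals a constant $\mu_j$. Almost everywhere outside it, $H_\psi g_j=H_\psi h$. Thus
$$H_\psi g_j-H_\psi h=(\mu_j-\mu+o(1))1_{A_j},$$
with $o(1)$ uniform. The left side has integral zero, so $\mu_j\to\mu$. Consequently
$$\nabla^2f(\nabla g_j):\nabla^2(g_j-h)=H_\psi h-H_\psi g_j+\big(\nabla^2f(\nabla h)-\nabla^2f(\nabla g_j)\big):\nabla^2h\to0$$
in $L^\infty$. The $L^q$ estimates give $g_j\to h$ in $W^{2,q}$. Since $G(\mathbf c_{g_j})\le G(\mathbf c_h)$, Bonacini's result forces $g_j=h$ for large $j$. ∎

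## 8. Proof of Theorem C

Here $h_-=0$ and $h_+=\infty$, and constants may depend on $A_0$. The stress $\sigma^\flat=\mathbb Ce(u^\flat)$ satisfies $\sigma^\flat e_N=0$ and $|\sigma^\flat|\le Ce_0$. The flat film has energy $dW^\flat+f(0)$.

**Step 1: thin flat films are minimizers.** Assume $d(e_0^2+e_0^{2N})\le c_0$, with $c_0$ small. By Lemma 1 we can take $\Lambda_0\le Ce_0^2$. Any configuration with energy at most that of the flat film satisfies
$$\int_{\{y>0\}}W(e(u))+\xi_0(\mathbb T^n)\le Ce_0^2d.$$
Take $p=0$ and $r=c_1\min(1,e_0^{-2})$. Then at every point $\Psi\le C(c_1^{-n}c_0+c_1)$. Choose $c_1$ small, and then $c_0$ small. Corollary 9 gives a minimizer $\mathbf c_g$ of volume $d$, and Theorem 8 gives $|\nabla g|\le1$. It follows that $\max g\le C(d+d^{1/N})$, and so
$$e_0^2\max g\le Cc_0^{1/N}.$$

Write $u_g=u^\flat+\zeta$ on $P=\{0<y<g\}$. Then $\zeta$ is periodic and vanishes at $y=0$, and
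$$G(\mathbf c_g)-dW^\flat-f(0)=\int_PW(e(\zeta))+\int f_0(\nabla g)\,dx+\int_P\sigma^\flat:\nabla\zeta .$$
Use the divergence theorem, the relation $\sigma^\flat e_N=0$, the bound $|\zeta(x,g)|^2\le g\int_0^g|\partial_y\zeta|^2dy$, and Korn's inequality:
$$\Big|\int_P\sigma^\flat:\nabla\zeta\Big|\le Ce_0\int|\nabla g||\zeta(x,g)|\,dx\le Ce_0(\max g)^{1/2}\|\nabla g\|_2\|e(\zeta)\|_2.$$
For small $c_0$, this is absorbed by the two positive terms. So the flat film is a minimizer.

**Step 2: the threshold.** Given $\mathbf c$ of volume $d$ and $t>0$, insert a flat layer beneath it. That is, let $\mathbf c^t$ have profile $h+t$, crack $K+te_N$, and displacement
$$u(x,y-t)+\min(y^+,t)\,\mathbf b\qquad\text{on }\Omega_{h+t}.$$
Then $G(\mathbf c^t)=G(\mathbf c)+tW^\flat$. So if the flat film minimizes at volume $d+t$, it minimizes at volume $d$.

Let $d_*$ be the supremum of the volumes at which the flat film minimizes. Step 1 gives the stated lower bound. If $d_*<\infty$, the flat film also minimizes at $d_*$. Otherwise, cutting the top off a better competitor would give a better competitor at a slightly smaller volume.

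**Step 3: uniqueness.** Let $\mathbf c$ minimize at volume $d<d_*$, and take $0<t<d_*-d$. Then $\mathbf c^t$ is also a minimizer. By Theorem A, its displacement solves the elasticity system in the connected open set
$$\{0<y<t\}\cup\{x\in R,\ 0<y<h(x)+t\},$$
which has full measure in the film. The displacement is analytic there and equals $u^\flat$ for $y<t$. So it equals $u^\flat$ throughout.

The elastic energy of $\mathbf c$ is therefore $dW^\flat$. Hence $\xi_0(\mathbb T^n)=0$, and $\mathbf c$ is the flat film.

**Step 4: the upper bound.** We use the usual island construction; compare [GZ]. Take $h=(d/|D_\rho|)1_{D_\rho}$, and $u=(1-y/\rho)^+e_0A_0x$ in the island. Its energy is at most
$$f(0)+Ce_0^2\rho^N+Cd/\rho.$$
If $W^\flat>0$, then $W^\flat$ is a fixed positive multiple of $e_0^2$. Take $\rho=C_1e_0^{-2}$ with $C_1$ large, which is allowed when $e_0$ is large. The island then has less energy than the flat film whenever $d\ge C'e_0^{-2N}$. ∎
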